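\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=red, urlcolor=blue, citecolor=blue]{hyperref}

\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthma}{Theorem A}
\newtheorem*{mainthmb}{Theorem B}
\newtheorem*{mainthmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}


\begin{document}
\title[Uniruled MRCC quotients]{On uniruled maximal rationally chain connected quotients in characteristic $p>0$}
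\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Graber--Harris--Starr theorem fails for unirational fibres in every characteristic $p>0$, even if the fibres are simply connected, local sections exist everywhere, and arbitrary rational base changes are allowed. We construct a smooth projective simply connected $3$-fold fibred over $\mbP^1$ in unirational surfaces, all of whose rational curves lie in fibres. We deduce that every smooth projective variety is the maximal rationally chain connected quotient of a smooth projective variety with the same fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Every smooth projective variety has a maximal rationally chain connected (MRCC) fibration, in any characteristic (see \cite{Cam92}, \cite{KMM92} and \cite[IV.5]{Kol96}). Koll\'ar, Miyaoka and Mori asked whether its base can be uniruled (see \cite[Conjecture IV.5.6]{Kol96}). In characteristic $0$ it cannot, because a family of rationally connected varieties over a curve has a section, by Graber, Harris and Starr \cite{GHS03}.

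In characteristic $p>0$ the general results of this kind need free rational curves on the fibres. De Jong and Starr \cite{dJS03} obtain a section when the geometric generic fibre is normal and separably rationally connected. Shen \cite{She10} obtains a section after a Frobenius base change when it is normal and two general points are joined by a free rational curve. The fibres of an MRCC fibration need not contain any free rational curve. This leaves the problem of whether a family of rationally chain connected varieties over $\mbP^1$ has at least a rational multisection.

If multiple fibres are allowed, then Shioda's unirational Godeaux surfaces lead quickly to a negative answer in many characteristics; see Remark \ref{rem:godeaux}, which may well be known to experts. That construction depends on an \'etale cover of the total space, and the family has no local section at some points. Our first result shows that the answer is negative in every characteristic, even when neither obstruction is present.

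\begin{mainthma}[Theorem \ref{thm:threefold}]
Let $k$ be an algebraically closed field of characteristic $p>0$, and $\gamma$ a positive integer. There are a smooth projective simply connected $3$-fold $X$ over $k$ and a morphism $f:X\to\mbP^1$ with the following properties:
\begin{enumerate}
\item The geometric generic fibre is smooth, unirational and simply connected.
\item Every fibre contains a point at which $f$ is smooth.
\item If $C$ is a smooth projective curve and $C\to X$ is a morphism such that $C\to\mbP^1$ is finite of separable degree $d$, then $2g(C)-2\geq\gamma d$.
\end{enumerate}
In particular, $X$ is not rationally chain connected, and its MRCC quotient is $\mbP^1$.
\end{mainthma}

The generic fibre gives an arithmetic statement. Smooth projective rationally chain connected varieties over finite fields have rational points, by Esnault \cite{Esn03}, with no separability hypothesis. Over the perfect closure of $k(t)$, which is also a perfect $C_1$ field, even local solubility does not suffice.

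\begin{mainthmb}[Theorem \ref{thm:surface}]
Let $k$ be an algebraically closed field of characteristic $p>0$. There is a smooth projective, geometrically unirational and geometrically simply connected surface $S$ over $K=k(t)$ such that:
\begin{enumerate}
\item $S$ has a zero-cycle of degree $1$, and a point over every completion of $K$.
\item $S$ has no point over the perfect closure of any finite extension of $K$ of genus at most $1$.
\end{enumerate}
\end{mainthmb}

Finally, there is no restriction at all on MRCC quotients.

\begin{mainthmc}[Theorem \ref{thm:any-base}]
Let $Z$ be a smooth projective variety of dimension $m>0$ over an algebraically closed field of characteristic $p>0$. Then there are a smooth projective variety $Y$ of dimension $3m$ and a morphism $Y\to Z$ which is the MRCC fibration of $Y$ and induces an isomorphism $\pi_1(Y)\cong\pi_1(Z)$.
\end{mainthmc}

Thus arbitrarily many successive MRCC quotients may be needed to reach a variety which is not uniruled (Corollary \ref{cor:tower}).

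The surface $S$ is explicit. For a quadratic extension $L/K$, a polynomial $c\in k[t]$ and an integer $n$ dividing $q+1$, with $q$ a power of $p$, it is a smooth model of
\[
\Nm_{L/K}(A)=c\,x^n,\qquad \Nm_{L/K}(1-A)=c^2y^n.
\]
Over $L$ the unknown $A$ becomes a pair of independent coordinates $(A,B)$. There is then a parametrization in which $B$ is a $q$-th power and $A$ is not, in the spirit of Shioda's parametrization of the Fermat surface of degree $q+1$ \cite{Shi74}. Over a field which does not contain $L$, the two coordinates are Galois conjugate. They can therefore be made separable simultaneously, and the Hurwitz formula applies.

This use of the Hurwitz formula is the argument behind the Mason--Stothers theorem \cite{Sto81, Mas84}. Related ideas appear in the orbifold Mordell theorem of Kebekus, Pereira and Smeets \cite{KPS22}, and in Church's use of Frobenius descent to obstruct unirationality of quotients of products of curves \cite{Chu25}. Our surface is geometrically birational to such a quotient, but it is unirational, and the obstruction appears only after twisting.

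\section{Preliminaries}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are integral, and $\pi_1$ is the \'etale fundamental group.

\subsection{Rationally chain connected fibrations}

\begin{definition}
Let $X$ be a normal proper variety. A \emph{rationally chain connected fibration} of $X$ is a proper morphism $f:X^\circ\to Z^\circ$ from a dense open subset of $X$, such that $f_*\mcO_{X^\circ}=\mcO_{Z^\circ}$ and the geometric fibres are rationally chain connected. It is the \emph{MRCC fibration} if, as a rational map, it factors through every other one. Its base is then the \emph{MRCC quotient} of $X$. Both are defined up to birational equivalence; see \cite[IV.5.1, IV.5.2]{Kol96}.
\end{definition}

\begin{lemma}\label{lem:mrcc}
Let $f:X\to Z$ be a morphism of smooth projective varieties with $f_*\mcO_X=\mcO_Z$, and $Z^\circ\subseteq Z$ a dense open subset over which the geometric fibres are unirational varieties. Assume that, over every algebraically closed extension of $k$, each rational curve meeting $f^{-1}(Z^\circ)$ is contracted by $f$. Then $f$ is the MRCC fibration of $X$.
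\end{lemma}

\begin{proof}
Proper unirational varieties are rationally chain connected, so $f$ is a rationally chain connected fibration over $Z^\circ$. Let $X'\to Z'$ be another one, with generic fibre $G$, and let $\Omega\supseteq k(Z')$ be an uncountable algebraically closed field. Then $G_\Omega\subseteq X_\Omega$ meets $f^{-1}(Z^\circ)$, and any two of its closed points are joined by a chain of rational curves. Applying the hypothesis to one link at a time, we see that $f$ contracts $G_\Omega$ to a point. Hence $G$ maps into an affine open subset of $Z$. Since $H^0(G,\mcO_G)=k(Z')$, the morphism $G\to Z$ factors through $\Spec k(Z')$.
\end{proof}

\subsection{Fundamental groups}

A variety $V$ of dimension $r$ is \emph{purely inseparably unirational} if there is a dominant rational map $\mbP^r\bir V$ inducing a purely inseparable extension of function fields. The next two facts are standard consequences of purity of the branch locus \cite[X.3]{SGA1}.

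\begin{lemma}\label{lem:pi1}
\begin{enumerate}
\item A smooth projective purely inseparably unirational variety $V$ over an algebraically closed field is simply connected.
\item Let $f:X\to Z$ be a surjective morphism of smooth projective varieties whose geometric generic fibre is smooth, connected and simply connected. Let $X^{\rm sm}$ be the smooth locus of $f$. If $Z\setminus f(X^{\rm sm})$ has codimension at least $2$, then $\pi_1(X)\cong\pi_1(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\mbP^r\bir V$ is defined on an open set $W$ whose complement has codimension at least $2$, so $W$ is simply connected. Separable and purely inseparable extensions are linearly disjoint. Thus a connected finite \'etale cover of $V$ pulls back to a connected cover of $W$, and so it has degree $1$.

(2) The map on $\pi_1$ is surjective because the fibres are connected. Let $X'\to X$ be a connected finite \'etale cover, and $X'\to Z'\to Z$ the Stein factorization. The cover is trivial on the geometric generic fibre, so $X'\to X\times_ZZ'$ is an isomorphism over the generic point of $Z$. The scheme $X^{\rm sm}\times_ZZ'$ is smooth over $Z'$, hence normal. It is therefore the normalization of $X^{\rm sm}$ in $k(X')$, which is \'etale over $X^{\rm sm}$. By flat descent $Z'\to Z$ is \'etale over $f(X^{\rm sm})$, and by purity it is \'etale everywhere. It follows that $X'=X\times_ZZ'$.
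\end{proof}

\subsection{Covers of curves}

For a finite separable morphism $C'\to C$ of degree $d$ between smooth projective curves over $k$, the Hurwitz formula gives
\begin{equation}\label{eqn:hurwitz}
2g(C')-2\geq d\,(2g(C)-2)+\sum_{P\in C'}(e_P-1),
\end{equation}
where $e_P$ is the ramification index. This holds whether or not the ramification is tame. We also recall that if $k(C)/F_s$ is purely inseparable of degree $p^a$, with $k\subseteq F_s$, then $F_s=k(C)^{p^a}$ and $F_s$ has genus $g(C)$.

\begin{lemma}\label{lem:double}
Let $D\to\mbP^1$ and $C\to\mbP^1$ be finite separable morphisms of smooth projective curves, of degrees $2$ and $d$. Assume that $C\times_{\mbP^1}D$ is irreducible, and let $C'$ be its normalization. Then
\[
2g(C')-2\leq 2\,(2g(C)-2)+(2g(D)+2)\,d.
\]
\end{lemma}

\begin{proof}
The discriminant divisor of $D\to\mbP^1$ has degree $2g(D)+2$. Its pullback to $C$ is the discriminant of the finite flat cover $C\times_{\mbP^1}D\to C$, and normalization can only decrease the discriminant. Now apply the Hurwitz formula to $C'\to C$.
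\end{proof}

\section{Main Theorems}

\subsection{The generic fibre}\label{subsec:construction}

Fix a positive integer $\gamma$ and put $K=k(t)$. We make the following choices.
\begin{enumerate}
\item A power $q$ of $p$, and an odd integer $n\geq25$ dividing $q+1$. For example, take $(q,n)=(32,33)$ if $p=2$, and $q=p^4$, $n=(q+1)/2$ if $p$ is odd. Note that $p\nmid n$.
\item A separable double cover $D\to\mbP^1$, where $D$ is a smooth projective curve of genus $\gamma+1$. Put $L=k(D)$.
\item Distinct elements $a_{ij}\in k$, for $1\leq i\leq N:=n\gamma$ and $1\leq j\leq n-1$, over which $D\to\mbP^1$ is \'etale.
\end{enumerate}
Set
\[
c=\prod_{i=1}^{N}\prod_{j=1}^{n-1}(t-a_{ij})^j.
\]
Since $n$ is odd, $\deg c=Nn(n-1)/2$ is divisible by $n$. Hence
\begin{equation}\label{eqn:order-c}
\ord_v(c)\equiv0\pmod n\quad\text{for every }v\in\mbP^1(k)\text{ other than the }a_{ij}.
\end{equation}

Let $Q=\Res_{L/K}\mbP^1_L$ be the Weil restriction. It is a smooth projective surface with $Q(F)=\mbP^1(F\otimes_KL)$ for every field $F\supseteq K$. We write $(A,B)$ for the affine coordinates on $Q_L=\mbP^1\times\mbP^1$. Let $\ell_0,\ell_1,\ell_2$ be the linear forms on $\mbP^1$ which dehomogenize to $1$, $A$, $1-A$. Define
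\begin{align*}
\phi&:Q\to\mbP^2_K, & \phi&=(\Nm\ell_0:\Nm\ell_1:\Nm\ell_2),\\
\psi&:\mbP^2_K\to\mbP^2_K, & \psi&=(x_0^n:c\,x_1^n:c^2x_2^n).
\end{align*}
Over $L$ we have $\Nm\ell_i=\ell_i(A)\ell_i(B)$. At any point at most one $\ell_i(A)$ and at most one $\ell_i(B)$ vanish, so $\phi$ is a morphism.

Let $T$ be the fibre product of $\phi$ and $\psi$. It is finite and flat of degree $n^2$ over $Q$. The open subset $U=\{x_0x_1x_2\neq0\}\subseteq T$ is \'etale over $Q$. Its $F$-points are the solutions of
\begin{equation}\label{eqn:U}
\Nm(A)=c\,x^n,\quad \Nm(1-A)=c^2y^n,\qquad A\in F\otimes_KL,\quad x,y\in F^*.
\end{equation}
Over $L$ these equations become
\begin{equation}\label{eqn:U-split}
AB=c\,x^n,\qquad (1-A)(1-B)=c^2y^n.
\end{equation}

\begin{lemma}\label{lem:model}
There are a smooth projective geometrically integral surface $S$ over $K$ and a birational morphism $S\to T$ which is an isomorphism over $U$.
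\end{lemma}

\begin{proof}
The valuations along $A=0$ and $A=1$ show that $AB$ and $(1-A)(1-B)$ generate a subgroup $(\mbZ/n)^2$ of $\overline K(A,B)^*$ modulo $n$-th powers. By Kummer theory and flatness over $Q$, the surface $T$ is geometrically integral.

Over the separable closure $K^{\rm sep}$ we can absorb $c$ into the coordinates. Near a given geometric point of $Q$, choose $i$ with $\ell_i(A)\ell_i(B)\neq0$, and let $j,l$ be the other two indices. Put $\alpha_j=\ell_j(A)/\ell_i(A)$ and $\beta_j=\ell_j(B)/\ell_i(B)$, and similarly for $l$. Then $T$ is given by
\[
x_j^n=\alpha_j\beta_j,\qquad x_l^n=\alpha_l\beta_l.
\]
At most one of $\alpha_j,\alpha_l$ vanishes at the point, and it is then a local coordinate on the first factor. The same holds for $\beta_j,\beta_l$ on the second factor. By the Jacobian criterion $T$ is smooth unless, after possibly exchanging $j$ and $l$, we have $\alpha_j=\beta_j=0$.

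At such a point the second equation is \'etale, so $T$ is \'etale over the $A_{n-1}$ singularity $x_j^n=\alpha_j\beta_j$, and the point is $K^{\rm sep}$-rational. Repeatedly blowing up the singular points gives a smooth surface. At each step the centre is a finite Galois-stable set of $K^{\rm sep}$-points, so the resolution descends to $K$.
\end{proof}

\begin{lemma}\label{lem:unirational}
The surface $S_L$ is purely inseparably unirational over $L$.
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be independent variables. Put $h=(q+1)/n$, $\lambda=\xi^n/c$ and $\mu=\eta^n/c^2$, and define
\[
A=\frac{1-\mu}{\lambda-\mu},\quad B=(\lambda A)^q,\quad
x=\xi^q\Bigl(\frac Ac\Bigr)^h,\quad y=\eta^q\Bigl(\frac{1-A}{c^2}\Bigr)^h.
\]
Then $\lambda A+\mu(1-A)=1$, and taking $q$-th powers gives $1-B=\mu^q(1-A)^q$. Therefore
\[
AB=\lambda^qA^{q+1}=c\,x^n,\qquad (1-A)(1-B)=\mu^q(1-A)^{q+1}=c^2y^n.
\]
By \eqref{eqn:U-split} this defines a rational map $\mbA^2_L\bir U_L$. The subfield $L(A,B,x,y)$ of $L(\xi,\eta)$ contains $\xi^q$ and $\eta^q$, so the map is dominant and purely inseparable.
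\end{proof}

\begin{lemma}\label{lem:local}
The surface $S$ has a zero-cycle of degree $1$, and $S(K_v)\neq\emptyset$ for every $v\in\mbP^1(k)$, where $K_v$ is the completion of $K$ at $v$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:unirational} we have $S(L)\neq\emptyset$, so $S$ has a zero-cycle of degree $2$. The fibre of $U\to Q$ over a point $A\in k\setminus\{0,1\}$ is a zero-cycle of odd degree $n^2$. This proves the first assertion.

By Hensel's lemma, every element of $K_v^*$ whose valuation is divisible by $n$ is an $n$-th power. If $v$ is not one of the $a_{ij}$, then by \eqref{eqn:order-c} any $A\in k\setminus\{0,1\}$ extends to a solution of \eqref{eqn:U}. If $v=a_{ij}$, then $K_v\otimes_KL=K_v\times K_v$, and we take $(A,B)=(c,1-c^2)$. We get $AB=c(1-c^2)$ and $(1-A)(1-B)=c^2(1-c)$. The units $1-c^2$ and $1-c$ are $n$-th powers, so this also extends to a solution.
\end{proof}

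\subsection{The genus of a multisection}

We first treat separable solutions of \eqref{eqn:U}. Extracting $p$-th roots changes the exponent of $c$, so we allow any exponent prime to $n$. This is why $c$ was given zeros of every order $1,\dots,n-1$.

\begin{lemma}\label{lem:count}
Let $C\to\mbP^1$ be a finite separable morphism of degree $d$ from a smooth projective curve of genus $g$, and put $F=k(C)$. Assume that $E=F\otimes_KL$ is a field. Suppose that $A\in E$ is not a $p$-th power and satisfies
\begin{equation}\label{eqn:norms}
\Nm_{E/F}(A)\in c^rF^{*n},\qquad \Nm_{E/F}(1-A)\in c^{2r}F^{*n}
\end{equation}
for an integer $r$ prime to $n$. Then $2g-2\geq\gamma d$.
\end{lemma}

\begin{proof}
Let $C'$ be the smooth projective curve with function field $E$. Then $A:C'\to\mbP^1$ is finite and separable; let $\delta$ be its degree.

For $P\in C$ and $s\in\{0,1,\infty\}$, let $m_s(P)$ be the sum of the ramification indices of $A$ at the points of $A^{-1}(s)$ lying over $P$. Put $m(P)=m_0(P)+m_1(P)+m_\infty(P)$, and let $\nu(P)$ be the number of points of $A^{-1}\{0,1,\infty\}$ over $P$. Since $C'\to C$ has degree $2$, we have $\nu(P)\leq2$, and at least one of the three numbers $m_s(P)$ is zero. Define
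\[
w(P)=\tfrac13\,m(P)-\nu(P).
\]
As $\sum_Pm(P)=3\delta$, inequality \eqref{eqn:hurwitz} applied to $A$ gives
\begin{equation}\label{eqn:abc}
2g(C')-2\geq-2\delta+\sum_P\bigl(m(P)-\nu(P)\bigr)=\sum_Pw(P).
\end{equation}
Taking valuations at $P$ in \eqref{eqn:norms}, we also get
\begin{equation}\label{eqn:congruences}
\begin{aligned}
m_0(P)-m_\infty(P)&\equiv r\ord_P(c)\pmod n,\\
m_1(P)-m_\infty(P)&\equiv 2r\ord_P(c)\pmod n.
\end{aligned}
\end{equation}

Suppose first that $P$ does not lie over any $a_{ij}$. By \eqref{eqn:order-c} and \eqref{eqn:congruences} the three numbers $m_s(P)$ are congruent modulo $n$. One of them is zero, so all are divisible by $n$. Thus either $m(P)=\nu(P)=0$, or $w(P)\geq n/3-2$. In both cases $w(P)\geq0$.

Now consider the points over $a_{ij}$. Let $e_P$ denote the ramification index of $C\to\mbP^1$, and put $R_{ij}=\sum_{P\mapsto a_{ij}}(e_P-1)$. There are at most $d$ such points. Since $e\leq2(e-1)$ for $e\geq2$, at least $d-2R_{ij}$ of them have $e_P=1$. Write $\|b\|$ for the distance from an integer $b$ to $n\mbZ$. If $e_P=1$, then $\ord_P(c)=j$, and \eqref{eqn:congruences} gives
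\[
m(P)\geq|m_0(P)-m_\infty(P)|\geq\|rj\|.
\]
Using $\|rj\|\leq n/2$, we obtain
\begin{equation}\label{eqn:one-fibre}
\sum_{P\mapsto a_{ij}}w(P)\geq\frac{(d-2R_{ij})\|rj\|}{3}-2d
\geq d\Bigl(\frac{\|rj\|}{3}-2\Bigr)-\frac n3R_{ij}.
\end{equation}

Multiplication by $r$ permutes the non-zero residues modulo $n$, so $\sum_{j=1}^{n-1}\|rj\|=(n^2-1)/4$. As $n\geq25$, it follows that
\[
\sum_{j=1}^{n-1}\Bigl(\frac{\|rj\|}{3}-2\Bigr)=\frac{(n-1)(n-23)}{12}\geq4.
\]
Moreover $\sum_{i,j}R_{ij}\leq2g-2+2d$, by \eqref{eqn:hurwitz} applied to $C\to\mbP^1$. We sum \eqref{eqn:one-fibre} over $i$ and $j$, and combine the result with \eqref{eqn:abc} and Lemma \ref{lem:double}. This gives
\[
2(2g-2)+(2\gamma+4)d\ \geq\ 2g(C')-2\ \geq\ 4Nd-\frac n3(2g-2+2d).
\]
Since $N=n\gamma$, we conclude that
\[
\Bigl(2+\frac n3\Bigr)(2g-2)\geq\Bigl(4n\gamma-2\gamma-4-\frac{2n}3\Bigr)d\geq\Bigl(2+\frac n3\Bigr)\gamma d.
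\]
For the last inequality, the difference of the two coefficients of $d$ is $\gamma(11n/3-4)-4-2n/3\geq3n-8>0$.
\end{proof}

\begin{proposition}\label{prop:genus}
Let $F/K$ be a finite extension of genus $g$ and separable degree $d$. If $S(F)\neq\emptyset$, then $2g-2\geq\gamma d$.
\end{proposition}

\begin{proof}
Let $F_s=F^{p^a}$ be the separable closure of $K$ in $F$, and $C$ its smooth projective model. Then $C$ has genus $g$, and $C\to\mbP^1$ is separable of degree $d$. There are three cases.\\

\noindent
\textbf{Case I:} $L$ embeds into $F$ over $K$.\\
The image of $L$ lies in $F_s$, so there is a separable morphism $C\to D$ of degree $d/2$. By \eqref{eqn:hurwitz} we have $2g-2\geq(d/2)(2g(D)-2)=\gamma d$.\\

\noindent
\textbf{Case II:} $c\in F^{*n}$.\\
Then $c^{p^a}\in F_s^{*n}$, and hence $c\in F_s^{*n}$ because $p\nmid n$. Since $c$ has a simple zero at each $a_{i1}$, every point of $C$ over $a_{i1}$ has ramification index divisible by $n$. By \eqref{eqn:hurwitz},
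\[
2g-2\geq-2d+Nd\Bigl(1-\frac1n\Bigr)=\bigl((n-1)\gamma-2\bigr)d\geq\gamma d.
\]

\noindent
\textbf{Case III:} Neither of the above holds.\\
Now $E=F\otimes_KL$ is a field. An $F$-point of $S$ maps to an $F$-point of $T$. This consists of $A\in\mbP^1(E)$ and $(x_0:x_1:x_2)\in\mbP^2(F)$ such that
\[
\bigl(\Nm\ell_0(A):\Nm\ell_1(A):\Nm\ell_2(A)\bigr)=(x_0^n:c\,x_1^n:c^2x_2^n).
\]
If $A\in\mbP^1(k)$, then the left hand side is a point of $\mbP^2(k)$ with at least two non-zero coordinates. Hence $c$ or $c^2$ lies in $F^{*n}$. As $n$ is odd, this puts us in Case II. So $A\in E\setminus k$, and it satisfies \eqref{eqn:U} for some $x,y\in F^*$.

Put $E_s=F_s\otimes_KL$. Then $A^{p^a}$ is a non-constant element of $E_s$, so we can write $A^{p^a}=A_1^{p^b}$, where $A_1\in E_s$ is not a $p$-th power in $E_s$. We also have $(1-A)^{p^a}=(1-A_1)^{p^b}$. Raising \eqref{eqn:U} to the power $p^a$ gives
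\[
\Nm_{E_s/F_s}(A_1)^{p^b}\in c^{p^a}F_s^{*n},\qquad
\Nm_{E_s/F_s}(1-A_1)^{p^b}\in c^{2p^a}F_s^{*n}.
\]
Choose $r$ with $rp^b\equiv p^a\pmod n$. Then $r$ is prime to $n$, and $A_1$ satisfies \eqref{eqn:norms} over $F_s$. Lemma \ref{lem:count} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:surface}
The smooth projective surface $S$ over $K=k(t)$ is geometrically unirational and geometrically simply connected. Moreover:
\begin{enumerate}
\item $S$ has a zero-cycle of degree $1$, and a point over every completion of $K$.
\item $S$ has no point over the perfect closure of any finite extension of $K$ of genus at most $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The geometric assertions follow from Lemma \ref{lem:unirational} and Lemma \ref{lem:pi1}(1), and (1) is Lemma \ref{lem:local}. A point over the perfect closure of $F$ is defined over some $F^{1/p^a}$, which has the same genus as $F$. By Proposition \ref{prop:genus} this genus is at least $2$.
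\end{proof}

\subsection{Fibrations over $\mbP^1$}

\begin{theorem}\label{thm:threefold}
For every positive integer $\gamma$ there are a smooth projective simply connected $3$-fold $X$ over $k$ and a morphism $f:X\to\mbP^1$ with the following properties:
\begin{enumerate}
\item The geometric generic fibre is smooth, purely inseparably unirational and simply connected.
\item Every fibre contains a point at which $f$ is smooth.
\item If $C$ is a smooth projective curve and $C\to X$ is a morphism such that $C\to\mbP^1$ is finite of separable degree $d$, then $2g(C)-2\geq\gamma d$. This remains true over every algebraically closed extension of $k$.
\end{enumerate}
In particular, $X$ is not rationally chain connected, and $f$ is its MRCC fibration.
\end{theorem}

\begin{proof}
Embed $S$ in some $\mbP^M_K$ and take its closure in $\mbP^M\times\mbP^1$. By \cite{CP08, CP09}, a projective $3$-fold over $k$ has a projective resolution which is an isomorphism over its regular locus. We obtain a smooth projective $3$-fold $X$ and a morphism $f:X\to\mbP^1$ with generic fibre $S$. In particular $f_*\mcO_X=\mcO_{\mbP^1}$, and (1) holds by Lemmas \ref{lem:unirational} and \ref{lem:pi1}(1).

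Let $v\in\mbP^1(k)$. By Lemma \ref{lem:local} and properness, $f$ has a section over $\Spec\widehat\mcO_{\mbP^1,v}$. The differential of $f$ is surjective at the image of the closed point, so $f$ is smooth there. This proves (2), and then $X$ is simply connected by Lemma \ref{lem:pi1}(2).

A morphism $C\to X$ as in (3) gives a point of $S(k(C))$, so the inequality follows from Proposition \ref{prop:genus}. The choices made in Subsection \ref{subsec:construction} remain valid over any algebraically closed extension of $k$, and the construction of $S$ commutes with such an extension. This proves (3). In particular $f$ contracts every rational curve.

Finally, the parametrization of Lemma \ref{lem:unirational} spreads out over a dense open subset of $D$. So the geometric fibres of $f$ over a dense open subset of $\mbP^1$ are smooth unirational surfaces, and Lemma \ref{lem:mrcc} applies.
\end{proof}

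\begin{remark}\label{rem:godeaux}
Here is the example with multiple fibres mentioned in the introduction. If $p\equiv2,3,4\pmod5$, then the Fermat quintic surface $V$ is unirational \cite{Shi77}, and $\mu_5$ acts freely on it with weights $(0,1,2,3)$. Let $D\to\mbP^1$ be a $\mu_5$-cover of positive genus. Every morphism from $\mbP^1$ to $(V\times D)/\mu_5$ lifts to the \'etale cover $V\times D$, so its image lies in a fibre over $D/\mu_5=\mbP^1$. This $3$-fold has infinite fundamental group, and its fibres over the branch points have multiplicity $5$.
\end{remark}

\subsection{Arbitrary bases}

We now pull back copies of $X$ along general pencils.

\begin{theorem}\label{thm:any-base}
Let $Z$ be a smooth projective variety of dimension $m>0$ over $k$. Then there are a smooth projective variety $Y$ of dimension $3m$ and a morphism $Y\to Z$ which is the MRCC fibration of $Y$ and induces an isomorphism $\pi_1(Y)\cong\pi_1(Z)$.
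\end{theorem}

\begin{proof}
Let $f:X\to\mbP^1$ be as in Theorem \ref{thm:threefold}. Choose a finite set $\Sigma\subseteq\mbP^1$ outside which $f$ is smooth with unirational geometric fibres. Let $H$ be a very ample line bundle on $Z$, put $V=H^0(Z,H)$, and choose a general element $(s_1,s_1',\dots,s_m,s_m')\in V^{2m}$. For $t=(u:u')\in\mbP^1$ write $s_{i,t}=us_i+u's_i'$. Define
\[
Y=\bigl\{(z,x_1,\dots,x_m)\in Z\times X^m\ :\ s_{i,f(x_i)}(z)=0\text{ for }1\leq i\leq m\bigr\}.
\]

We claim that the following holds. Suppose that $s_{i,t_i}(z)=0$ for all $i$, and let $I$ be the set of those $i$ for which either $t_i\in\Sigma$ or $z$ is a base point of the $i$-th pencil. Then the differentials $ds_{i,t_i}(z)$, for $i\in I$, are linearly independent.

To prove this, fix disjoint subsets $I_1,I_2\subseteq\{1,\dots,m\}$ with non-empty union $I$. The tuples $(z,t_1,\dots,t_m)$ with $t_i\in\Sigma$ for $i\in I_1$ form a set of dimension at most $2m-|I_1|$. For a fixed tuple, consider the following conditions on $V^{2m}$:
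\begin{itemize}
\item all the $s_{i,t_i}$ vanish at $z$, which has codimension $m$;
\item for each $i\in I_2$ a second member of the $i$-th pencil vanishes at $z$, which has codimension $|I_2|$;
\item the differentials indexed by $I$ are dependent, which has codimension $m-|I|+1$.
\end{itemize}
These conditions are independent because $H$ is very ample. Their total codimension is $2m-|I_1|+1$, so a general element of $V^{2m}$ satisfies them for no tuple. This proves the claim.

Consider a point of $Y$, and put $t_i=f(x_i)$. The $i$-th equation of $Y$ involves only $z$ and $x_i$, and for $i\notin I$ its derivative in $x_i$ is non-zero. Hence a linear relation among the differentials of the equations involves only indices in $I$, and it is trivial by the claim. So $Y$ is smooth of dimension $3m$. Every closed fibre of $Y\to Z$ is a product of fibres of $f$ and copies of $X$, so it is non-empty and connected. Therefore $Y$ is a smooth projective variety.

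The pencils define a rational map $\tau:Z\bir(\mbP^1)^m$, which is a morphism outside a closed subset of codimension at least $2$. It is generically finite, since for general pencils it is \'etale at a prescribed point. Away from the base loci, $Y\to Z$ is the pullback of $X^m\to(\mbP^1)^m$ by $\tau$. Its geometric generic fibre is thus a product of smooth projective purely inseparably unirational surfaces. Such a product is again purely inseparably unirational, hence simply connected. By Theorem \ref{thm:threefold}(2), every fibre over a point outside the base loci meets the smooth locus of $Y\to Z$. Lemma \ref{lem:pi1}(2) now gives $\pi_1(Y)\cong\pi_1(Z)$.

Let $Z^\circ$ be a dense open subset, disjoint from the base loci, on which $\tau$ is quasi-finite and takes values in $(\mbP^1\setminus\Sigma)^m$. The geometric fibres over $Z^\circ$ are unirational. By Theorem \ref{thm:threefold}(3), each $f(x_i)$ is constant on any rational curve in $Y$, over any algebraically closed extension of $k$. If the image of such a curve in $Z$ meets $Z^\circ$, then it is contracted by $\tau$, so it is a point. By Lemma \ref{lem:mrcc}, the morphism $Y\to Z$ is the MRCC fibration of $Y$.
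\end{proof}

\begin{corollary}\label{cor:tower}
There is an infinite sequence
\[
\cdots\to X_3\to X_2\to X_1=\mbP^1\to\Spec k
\]
of smooth projective simply connected varieties with $\dim X_i=3^{i-1}$, in which every morphism is the MRCC fibration of its source.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:any-base} repeatedly, starting with $Z=\mbP^1$.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[Cam92]{Cam92}
F.~Campana, \textsl{Connexit\'e rationnelle des vari\'et\'es de Fano},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{25}, 539--545 (1992).

\bibitem[Chu25]{Chu25}
B.~Church, \textsl{Obstructions to unirationality for product-quotient surfaces over $\overline{\mathbb F}_p$},
arXiv:2508.14876 (2025).

\bibitem[CP08]{CP08}
V.~Cossart and O.~Piltant, \textsl{Resolution of singularities of threefolds in positive characteristic. I},
J. Algebra \textbf{320}, 1051--1082 (2008).

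\bibitem[CP09]{CP09}
V.~Cossart and O.~Piltant, \textsl{Resolution of singularities of threefolds in positive characteristic. II},
J. Algebra \textbf{321}, 1836--1976 (2009).

\bibitem[dJS03]{dJS03}
A.~J. de~Jong and J.~Starr, \textsl{Every rationally connected variety over the function field of a curve has a rational point},
Amer. J. Math. \textbf{125}, 567--580 (2003).

\bibitem[Esn03]{Esn03}
H.~Esnault, \textsl{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point},
Invent. Math. \textbf{151}, 187--191 (2003).

\bibitem[GHS03]{GHS03}
T.~Graber, J.~Harris and J.~Starr, \textsl{Families of rationally connected varieties},
J. Amer. Math. Soc. \textbf{16}, 57--67 (2003).

\bibitem[KMM92]{KMM92}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \textsl{Rationally connected varieties},
J. Algebraic Geom. \textbf{1}, 429--448 (1992).

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \textsl{Rational curves on algebraic varieties},
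Ergeb. Math. Grenzgeb. (3) \textbf{32}, Springer-Verlag, Berlin, 1996.

\bibitem[KPS22]{KPS22}
S.~Kebekus, J.~V. Pereira and A.~Smeets, \textsl{Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell},
Duke Math. J. \textbf{171} (2022).

\bibitem[Mas84]{Mas84}
R.~C. Mason, \textsl{Diophantine equations over function fields},
London Math. Soc. Lecture Note Ser. \textbf{96}, Cambridge University Press, 1984.

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \textsl{Rev\^etements \'etales et groupe fondamental},
Lecture Notes in Math. \textbf{224}, Springer-Verlag, Berlin, 1971.

\bibitem[She10]{She10}
M.~Shen, \textsl{Foliations and rational connectedness in positive characteristic},
J. Algebraic Geom. \textbf{19}, 531--553 (2010).

\bibitem[Shi74]{Shi74}
T.~Shioda, \textsl{An example of unirational surfaces in characteristic $p$},
Math. Ann. \textbf{211}, 233--236 (1974).

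\bibitem[Shi77]{Shi77}
T.~Shioda, \textsl{Some results on unirationality of algebraic surfaces},
Math. Ann. \textbf{230}, 153--168 (1977).

\bibitem[Sto81]{Sto81}
W.~W. Stothers, \textsl{Polynomial identities and Hauptmoduln},
Quart. J. Math. Oxford (2) \textbf{32}, 349--370 (1981).

\end{thebibliography}

\end{document}
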